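\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\sd}{\mathsf d}
\newcommand{\sa}{\mathsf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
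\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[Non-Hermitian Matrices and Stochastic Operators]{On the Convergence of Non-Hermitian Random Matrices to Stochastic Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the non-self-adjoint random operators
\[
-(1-\theta)\partial_x^2+\theta\partial_x+x+2\sqrt{(1-\theta)/\beta}\;W'-\sqrt{2\theta}\;\Xi,\qquad 0\le\theta\le1,
\]
on the half-line, where $W'$ is a white noise and $\Xi$ is a Volterra operator whose kernel is a two-dimensional white noise. We prove that they are the norm-resolvent limits of real and complex elliptic Ginibre matrices at their rightmost edge, for every degree of non-Hermiticity. The case $\theta=0$ is the stochastic Airy operator. The case $\theta=1$ is a first-order operator whose spectrum is the Ginibre edge process.

The convergence holds for a large class of Hessenberg matrices with non-Gaussian entries. As applications, we obtain Ginibre edge statistics for a class of band matrices, and we show that any number of Arnoldi steps much larger than $\sqrt n$ resolves the edge eigenvalues of an $n\times n$ Ginibre matrix.
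\end{abstract}

\maketitle

\section{Introduction}

\subsection{Operator Limits of Random Matrices}

An operator limit describes the local eigenvalue statistics of a large random matrix as the spectrum of a single random operator. The basic example is the {\bf stochastic Airy operator}
\[
\mathrm{SAO}_\beta=-\partial_x^2+x+\tfrac2{\sqrt\beta}W'(x)
\]
on $\R_+=[0,\infty)$ with a Dirichlet condition, where $W$ is a standard Brownian motion. Building on the tridiagonal models of \cite{DE,Trotter}, Edelman and Sutton \cite{ES} predicted, and Ram\'irez, Rider and Vir\'ag \cite{RRV} proved, that this is the edge limit of the $\beta$-Hermite ensemble. The theory was extended to spiked models \cite{BV}, to convex polynomial potentials \cite{KRV}, and to the level of semigroups \cite{GLS,GS}. See \cite{Kwak,PP} for recent developments.

Our starting point is the work of Gaudreau Lamarre \cite{GL}, which brought non-symmetric tridiagonal matrices into this framework. The limit found there is still self-adjoint, and the eigenvalues are shown to converge when they are real. Complex eigenvalues are the subject of an open question in \cite[Section 3.1]{GL}. Behind that question lies a more basic one: can the two-dimensional spectra of non-Hermitian random matrix theory be described by operator limits?

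\subsection{Edges of Non-Hermitian Matrices}

The standard family of non-Hermitian models is the {\bf elliptic ensemble}
\begin{equation}\label{eq:elliptic}
X_n=\sqrt\tau\,S_n+\sqrt{1-\tau}\,Y_n,\qquad 0\le\tau\le1.
\end{equation}
Here $Y_n$ is a real ($\beta=1$) or complex ($\beta=2$) Ginibre matrix, that is, it has independent standard Gaussian entries. The matrix $S_n$ is an independent GOE or GUE matrix, with variance $1$ off the diagonal and $2/\beta$ on it. The eigenvalues fill an ellipse with rightmost point $(1+\tau)\sqrt n$.

Near that point one finds the Airy$_\beta$ process when $\tau=1$, and the Ginibre edge process \cite{BS,FH} when $\tau=0$. The latter is also the edge limit for general matrices with i.i.d.\ entries \cite{CES}. The crossover takes place when $1-\tau$ is of order $n^{-1/3}$. It was found by Bender \cite{Bender} in the complex case and by Akemann and Phillips \cite{AP} in the real case; see also \cite{BL}.

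The non-Hermitian limits are known through their correlation kernels. To our knowledge, no operator has been attached to any of them. The closest earlier work is that of Krishnapur and Vir\'ag \cite{KV}. They used the Hessenberg form of the complex Ginibre matrix to construct a random analytic function whose zeros are the bulk process. Li and Valk\'o \cite{LV} obtained edge limits for truncated circular ensembles, which are rank-one departures from normality.

\subsection{Overview of Main Results}

We show that all of these edge processes are spectra of the operators
\begin{equation}\label{eq:formal}
\begin{gathered}
-(1-\theta)\partial_x^2+\theta\partial_x+x+2\sqrt{(1-\theta)/\beta}\;W'(x)-\sqrt{2\theta}\;\Xi,\\
\Xi f(x)=\int_x^\infty\xi(x,y)f(y)\,dy,
\end{gathered}
\end{equation}
where $\xi$ is a real or complex white noise in two variables, $\theta\in[0,1]$, and $f(0)=0$. In particular, the Ginibre edge process is the spectrum of
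\[
\partial_x+x-\sqrt2\,\Xi .
\]

Firstly, we construct \eqref{eq:formal} as a closed operator with compact resolvent (Theorem \ref{thm:construction}). No renormalization is needed, although $\Xi$ does not map $L^2$ to itself. The operator acts on the weighted space $L^2(\R_+,e^{2x}dx)$. Some change of norm is unavoidable: the least singular value of $Y_n-\sqrt n$ is of order $n^{-1/4}$ (see \cite{CES}), while the eigenvalue spacing is of order one.

Secondly, we prove norm-resolvent convergence to \eqref{eq:formal} for a general class of Hessenberg matrices, in every regime of $\tau=\tau_n$ (Theorem \ref{thm:main}). This class contains the Hessenberg form of \eqref{eq:elliptic}. Eigenvalues, eigenvectors and spectral projections converge as a consequence. For $\theta<1$ we also obtain the convergence of semigroups and of the rightmost eigenvalue (Theorem \ref{thm:semigroup}).

We do not treat the general potentials of \cite{GL}, and we make no claim about the Hessenberg form of full non-Gaussian matrices.

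\subsection{Organization}

Section \ref{sec:results} contains the models and the main results, and Section \ref{sec:applications} the applications. Section \ref{sec:determinants} explains how a resolvent can be perturbed by white noise. Sections \ref{sec:tridiagonal} and \ref{sec:cutoff} contain the two main estimates. The theorems are proved in Sections \ref{sec:proofmain} and \ref{sec:proofsemigroup}.

\section{Setup and Main Results}\label{sec:results}

\subsection{Random Matrix Models}

Let $\tau=\tau_n\in[0,1]$. For each $n$, consider real random variables $\eta_k$ ($1\le k<n$) and $d_k$ ($1\le k\le n$), and complex random variables $g_{kj}$ ($1\le k\le j\le n$). Put $\chi_k:=\sqrt{n-k}+\eta_k$. Define a tridiagonal matrix $J_n$ and an upper triangular matrix $G_n$ by
\begin{gather*}
J_n(k,k)=\sqrt\tau\,d_k,\qquad J_n(k+1,k)=\chi_k,\qquad J_n(k,k+1)=\tau\chi_k,\\
G_n(k,k)=\sqrt{1-\tau}\,g_{kk},\qquad G_n(k,j)=\sqrt{1-\tau^2}\,g_{kj}\quad(j>k).
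\end{gather*}
Our model is the Hessenberg matrix $M_n:=J_n+G_n$.

Let $m=m_n$ be the least positive integer such that $a_n+b_n\le1$, where
\begin{equation}\label{eq:ab}
a_n:=\frac n{m^3},\qquad b_n:=\frac{2n(1-\tau)}{(1+\tau)m^2}.
\end{equation}
Then $n^{1/3}\le m=O(\sqrt n)$ and $a_n+b_n\to1$. Put $x_k:=k/m$.

\begin{definition}[Rescaled Matrix]
With $\gamma_n:=2\sqrt n/((1+\tau)m)$ and $E_n:=\mathrm{diag}(e^{x_1},\dots,e^{x_n})$, we set
\[
H_n:=\gamma_n\,E_n\big((1+\tau)\sqrt n-M_n\big)E_n^{-1}.
\]
\end{definition}

The eigenvalues of $H_n$ are the numbers $\gamma_n((1+\tau)\sqrt n-\lambda)$, where $\lambda$ ranges over the eigenvalues of $M_n$.

\begin{notation}
We write $L^2=L^2(\R_+,dx)$. We identify $f\in\C^n$ with the function equal to $f_k$ on $[x_{k-1},x_k)$ and to zero after $x_n$. Thus $\ip hf=m^{-1}\sum_k\bar h_kf_k$. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The letters $c,C$ denote positive constants that may change from line to line.
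\end{notation}

\subsection{Continuum Limit}

We use the unitary map $f\mapsto e^xf$ from $L^2(\R_+,e^{2x}dx)$ to $L^2$, and work in $L^2$ from now on. This replaces $\partial_x$ by $\partial_x-1$ and $\xi(x,y)$ by $e^{x-y}\xi(x,y)$. Fix $\theta\in[0,1]$ and $\beta\in(0,\infty]$, and let $W$ and $\xi$ be independent. In the complex case we normalize $\xi$ so that $\E|\xi(A)|^2$ is the area of $A$.

\begin{definition}[Local Part]
Let
\[
\cA:=-(1-\theta)(\partial_x-1)^2+\theta(\partial_x-1)+x+2\sqrt{(1-\theta)/\beta}\;W',
\]
with boundary condition $f(0)=0$. For $\theta<1$, this is the operator associated with the corresponding form on
\[
L^*:=\{f\in H^1(\R_+):f(0)=0,\ \sqrt x\,f\in L^2\}.
\]
For $\theta=1$, it is the operator with resolvent
\[
(\cA+\zeta)^{-1}g(x)=\int_0^xe^{-(x^2-y^2)/2-(\zeta-1)(x-y)}g(y)\,dy .
\]
\end{definition}

By \cite[Section 2]{RRV}, the form of $\mathrm{SAO}_\beta$, defined by integrating $W'$ by parts, is almost surely closed and bounded below on $L^*$. For $\theta<1$, our form differs from a rescaling of it by terms of order at most one. Hence it is closed and sectorial, and $C_c^\infty(0,\infty)$ is a core. In both cases $\cA$ is closed and densely defined.

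\begin{definition}[Nonlocal Part]
For deterministic $h,f\in L^2$, define the Wiener integral
\[
\ip h{Zf}:=\sqrt{2\theta}\iint_{x<y}\overline{h(x)}\,e^{x-y}f(y)\,\xi(dx,dy).
\]
Let $Z^{(N)}$ be the finite-rank operator obtained by restricting this form to functions that vanish outside $[0,N]$ and are constant on dyadic intervals of length $2^{-N}$.
\end{definition}

We next specify the topology. A closed subspace $\Gamma\subset L^2\oplus L^2$ {\bf has resolvent $R$ at $\zeta\in\C$} if $R$ is a bounded operator and
\[
\Gamma=\{(Rg,\,g-\zeta Rg):g\in L^2\}.
\]
We identify a closed operator $S$ with its graph, so that $R=(S+\zeta)^{-1}$. We identify an $n\times n$ matrix $S$ with $\{(f,Sf+h):f\in\C^n,\ h\perp\C^n\}$, so that $R$ is $(S+\zeta)^{-1}$ extended by zero.

Let $\gap(\Gamma,\Gamma')$ be the norm of the difference of the two orthogonal projections. This is a complete metric. The automorphism $(f,h)\mapsto(h+\zeta f,f)$ maps $\Gamma$ onto the graph of $R$. Therefore the comparison of gap and norm for bounded operators \cite[Section IV.2]{Kato} gives two facts.
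\begin{itemize}
\item[(G1)] If $\Gamma,\Gamma'$ have resolvents $R,R'$ at $\zeta$, then $\gap(\Gamma,\Gamma')\le C_\zeta\|R-R'\|$.
\item[(G2)] Suppose $\Gamma_j\to\Gamma$. Then $\Gamma$ has a resolvent $R$ at $\zeta$ if and only if, along some subsequence, the $\Gamma_j$ have resolvents $R_j$ at $\zeta$ with bounded norms. In that case $R_j$ exists for all large $j$, and $\|R_j-R\|\to0$.
\end{itemize}
Let $\mathfrak G$ be the closure of the set of subspaces that have a compact resolvent at some point. It is a Polish space.

\subsection{Technical Assumptions}

\begin{assumption}[Regime]\label{as:regime}
The sequence $n^{1/3}(1-\tau_n)$ converges to some $\kappa\in[0,\infty]$. We let $\theta\in[0,1]$ solve $\theta=\kappa(1-\theta)^{2/3}$, with $\theta=1$ if $\kappa=\infty$.
\end{assumption}

Since $b_n=\frac2{1+\tau}n^{1/3}(1-\tau)a_n^{2/3}$, this gives $b_n\to\theta$ and $a_n\to1-\theta$.

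\begin{assumption}[Independence and Moments]\label{as:moments}
For each $n$, the variables $\eta_k,d_k,g_{kj}$ are independent. Their fourth moments are bounded uniformly in $n,k,j$. Moreover $\chi_k>0$, $\E d_k=\E g_{kj}=0$, and $|\E\eta_k|\le C/\sqrt{n-k}$.
\end{assumption}

\begin{assumption}[Variances]\label{as:variances}
For some $\beta\in(0,\infty]$, we have $\mathrm{Var}(\eta_k)\to1/(2\beta)$ and $\mathrm{Var}(d_k)\to2/\beta$ uniformly in $k\le n/2$. Regard $\E|g_{kj}|^2$ and $\E g_{kj}^2$ as step functions on the cells $[x_{k-1},x_k)\times[x_{j-1},x_j)$. They converge weak-$*$ in $L^\infty(\{0<x<y\})$ to the constants $1$ and $\varrho\in\{0,1\}$, respectively.
\end{assumption}

We take $\xi$ to be real if $\varrho=1$ and complex if $\varrho=0$.

\subsection{Main Theorems}

\begin{theorem}\label{thm:construction}
Let $\theta\in[0,1]$ and $\beta\in(0,\infty]$, and let $\xi$ be real or complex. As $N\to\infty$, the operators $\cA-Z^{(N)}$ converge in probability in $\mathfrak G$. Almost surely, the limit $\cH$ is a closed, densely defined operator with compact resolvent.
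\end{theorem}

We take $\cH$ as the meaning of \eqref{eq:formal}. Defining a singular operator through regularizations of its noise is standard for Anderson Hamiltonians; see \cite{Labbe}.

\begin{theorem}\label{thm:main}
Suppose that Assumptions \ref{as:regime}--\ref{as:variances} hold. Then $H_n\to\cH$ in distribution in $\mathfrak G$. Consequently, there is a coupling under which the following hold almost surely.
\begin{enumerate}
\item For every $z\notin\spec\cH$, we have $\|(H_n-z)^{-1}-(\cH-z)^{-1}\|\to0$.
\item For every disc whose boundary avoids $\spec\cH$, the Riesz projections of $H_n$ converge in norm to that of $\cH$. The eigenvalues in the disc converge, counted with algebraic multiplicity.
\item If $\mu$ is a simple eigenvalue of $\cH$ with eigenfunction $f$, then the corresponding right eigenvector of $M_n$, suitably normalized, converges in $L^2$ to $e^{-x}f$.
\end{enumerate}
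\end{theorem}

\begin{theorem}\label{thm:semigroup}
Suppose in addition that $\theta<1$. Then $-\cH$ almost surely generates a holomorphic semigroup. Jointly in distribution with $H_n\to\cH$, we have $e^{-tH_n}\to e^{-t\cH}$ in operator norm for each $t>0$, and
\[
\min\re\spec H_n\to\min\re\spec\cH\qquad\text{in }(-\infty,\infty].
\]
Here $e^{-tH_n}$ is extended by zero, and $\min\emptyset=\infty$.
\end{theorem}

\section{Applications to Random Matrices}\label{sec:applications}

\subsection{Application 1. Ginibre and Elliptic Ensembles}

\begin{corollary}\label{cor:elliptic}
Let $X_n$ be the real or complex elliptic ensemble \eqref{eq:elliptic}, and let Assumption \ref{as:regime} hold. Then $X_n$ is unitarily equivalent to a matrix $M_n$ satisfying the hypotheses of Theorem \ref{thm:main}, with real noise if $\beta=1$ and complex noise if $\beta=2$. In particular, the points
\[
\gamma_n\big((1+\tau_n)\sqrt n-\lambda\big),\qquad\lambda\in\spec X_n,
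\]
converge in distribution to $\spec\cH$. The angles between right eigenvectors associated with simple limiting eigenvalues converge jointly with them.

If $\tau=0$, the same holds for $X_n/z_0$ whenever $|z_0|=1$. The noise is real if $\beta=1$ and $z_0=\pm1$, and is complex otherwise.
\end{corollary}

The known limits thus identify the spectrum of $\cH$. For example, $\gamma_n\to\sqrt2$ when $\tau=0$, so the classical edge kernel \cite{FH} gives the following.

\begin{corollary}\label{cor:kernel}
With complex noise, the spectrum of $\partial_x+x-\sqrt2\,\Xi$ is the determinantal point process on $\C$ whose kernel with respect to Lebesgue measure is
\[
\frac1{4\pi}\exp\Big(\frac{\mu\bar\nu}2-\frac{|\mu|^2+|\nu|^2}4\Big)\,\mathrm{erfc}\Big(-\frac{\mu+\bar\nu}2\Big).
\]
\end{corollary}

In the same way, $\theta=1$ with real noise gives the real edge process of \cite{BS}. The values $0<\theta<1$ give the crossover processes of \cite{AP,Bender}, up to the change of variables between the normalizations.

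\begin{remark}
The process in Corollary \ref{cor:kernel} has infinite expected number of points in every left half-plane. Since it is determinantal with a Hermitian kernel, it has infinitely many points there almost surely. Hence $-\cH$ generates no strongly continuous semigroup in that case, and Theorem \ref{thm:semigroup} cannot extend to $\theta=1$.
\end{remark}

\subsection{Application 2. Band Matrices}

\begin{corollary}\label{cor:band}
Let $w_n/\sqrt n\to\infty$. Consider the $n\times n$ matrix with entries $\sqrt{n-k}$ at $(k+1,k)$, independent copies of a variable $g$ at the positions $0\le j-k\le w_n$, and zeros elsewhere. Assume that $\E g=0$, $\E|g|^2=1$ and $\E|g|^4<\infty$, and that either $g$ is real or $\E g^2=0$. Then its eigenvalues, recentered at $\sqrt n$, have the same local limit as those of the real or complex Ginibre matrix, respectively.
\end{corollary}

This is Theorem \ref{thm:main} with $\tau=0$ and $\beta=\infty$. Indeed, $\cH$ does not depend on $\beta$ when $\theta=1$.

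\subsection{Application 3. Arnoldi's Method}

The eigenvalues of the top-left $k\times k$ corner of $M_n$ are the Ritz values produced by $k$ steps of Arnoldi's method started at the first basis vector.

\begin{corollary}\label{cor:arnoldi}
In the setting of Theorem \ref{thm:main}, let $\hat H_n$ be the top-left $k_n\times k_n$ corner of $H_n$, where $k_n/m_n\to\infty$. Then $\gap(H_n,\hat H_n)\to0$ in probability. Thus $H_n$ and $\hat H_n$ converge jointly to the same operator.
\end{corollary}

For a Ginibre matrix, any number of steps much larger than $\sqrt n$ therefore locates the eigenvalues near a given edge point to within $o(1)$ of their spacing. The proof is in Section \ref{sec:proofarnoldi}.

\subsection{Proof of Corollary \ref{cor:elliptic}}

We use Householder reduction, as in \cite{DE,KV,Trotter}. Let $v$ be the first column of $X_n$ below the diagonal, which is a standard Gaussian vector. The first row to the right of the diagonal equals $\tau v^*+\sqrt{1-\tau^2}\,g^\top$, where $g$ is an independent standard Gaussian vector.

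Choose an orthogonal or unitary matrix $U$, depending only on $v$, that maps $v$ to $|v|$ times the first basis vector. Conjugate $X_n$ by $1\oplus U$. The first column becomes $(|v|,0,\dots,0)^\top$ below the diagonal. The first row becomes $\tau(|v|,0,\dots,0)$ plus $\sqrt{1-\tau^2}$ times an independent standard Gaussian vector. The lower block is again an independent elliptic matrix.

We now iterate. Later steps act on earlier rows only by rotating independent standard Gaussian vectors. We obtain $M_n$ in which $\sqrt\beta\,\chi_k$ is a chi variable with $\beta(n-k)$ degrees of freedom, $d_k$ is $N(0,2/\beta)$, and the $g_{kj}$ are standard Gaussians. These variables satisfy Assumptions \ref{as:moments} and \ref{as:variances}.

If $\tau=0$, conjugating $M_n/z_0$ by $\mathrm{diag}(z_0^k)$ restores the subdiagonal and replaces $g_{kj}$ by $z_0^{k-j-1}g_{kj}$. In the real case the second moments become $z_0^{2(k-j-1)}$. They equal $1$ if $z_0=\pm1$, and tend weak-$*$ to zero otherwise. \qed

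\section{From Matrices to Random Determinants}\label{sec:determinants}

Write $H_n=A_n-Z_n$, where
\begin{equation}\label{eq:AZ}
A_n^s:=\gamma_nE_n^s\big((1+\tau)\sqrt n-J_n\big)E_n^{-s},\qquad A_n:=A_n^1,\qquad Z_n:=\gamma_nE_nG_nE_n^{-1}.
\end{equation}
Since $\gamma_n^2(1-\tau^2)=2b_n$, we have
\begin{equation}\label{eq:Zn}
Z_n(k,j)=\sqrt{2b_n}\,e^{x_k-x_j}g_{kj}\quad(j>k),\qquad Z_n(k,k)=\sqrt{2b_n/(1+\tau)}\;g_{kk}.
\end{equation}
If $K=(A_n+\zeta)^{-1}$, then the resolvent of $H_n$ at $\zeta$ is $(1-KZ_n)^{-1}K$. The norm of $KZ_n$ is not bounded in $n$, so we control this expression by Cramer's rule.

\subsection{Second Moments}

In this section, $Z$ denotes a random operator on a separable Hilbert space with the following property. In some deterministic orthonormal basis it has finitely many nonzero entries, and these are independent and centered, with $\E|Z_{ij}|^2\le s^2$. For a deterministic Hilbert--Schmidt operator $K$, put
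\[
\sd(K,Z):=\det(1-KZ),\qquad\sa(K,Z):=\sd(K,Z)\,(1-KZ)^{-1}K .
\]
Both are polynomials in the entries of $Z$. The next lemma rests on the orthogonality of the minors of $Z$, an idea used for the spectral radius in \cite{BCG}.

\begin{lemma}\label{lem:det}
\begin{enumerate}
\item If $s\|K\|_2\le1/2$, then
\[
\E|\sd-1|^2\le2s^2\|K\|_2^2,\qquad\E|\sd-1+\tr KZ|^2\le2s^4\|K\|_2^4,\qquad\E\|\sa\|_2^2\le2\|K\|_2^2 .
\]
\item Fix $s$ and an arbitrary Hilbert--Schmidt operator $K$. As $\|K'-K\|_2\to0$,
\[
\sup_Z\,\E\big[|\sd(K',Z)-\sd(K,Z)|^2+\|\sa(K',Z)-\sa(K,Z)\|_2^2\big]\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula,
\[
\sd=\sum_{r\ge0}(-1)^r\sum_{|I|=|J|=r}\det K_{J,I}\,\det Z_{I,J},\qquad\sa_{ji}=-\frac{\partial\s d}{\partial Z_{ij}} .
\]
Distinct multilinear monomials in independent centered variables are orthogonal. Hence the minors $\det Z_{I,J}$ are orthogonal, and $\E|\det Z_{I,J}|^2\le r!\,s^{2r}$. The $r$-th terms $\sd_r,\sa_r$ are linear in the exterior power $\wedge^rK$, they are orthogonal for different $r$, and
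\begin{equation}\label{eq:chaos}
\E|\sd_r|^2\le s^{2r}\,r!\,\|{\wedge^r}K\|_2^2,\qquad\E\|\sa_r\|_2^2\le s^{2r-2}\,r^2(r-1)!\,\|{\wedge^r}K\|_2^2 .
\end{equation}
The factor $r^2$ counts the pairs $(i,j)\in I\times J$. Since $r!\,\|{\wedge^r}K\|_2^2\le\|K\|_2^{2r}$, part (1) follows.

The bounds \eqref{eq:chaos} also hold for differences, with $\wedge^rK'-\wedge^rK$ in place of $\wedge^rK$. Each term then tends to zero. To control the tails of the series, it suffices to show that for every $t>0$ the quantity
\[
\sum_rt^r\,r!\,\|{\wedge^r}K'\|_2^2=\int_0^\infty e^{-u}\det(1+ut\,K'^*K')\,du
\]
is bounded for $K'$ near $K$. This holds because
\[
\log\det(1+uK'^*K')\le\log\det(1+2uK^*K)+2u\|K'-K\|_2^2,
\]
and the first term on the right is $o(u)$ as $u\to\infty$.
\end{proof}

\subsection{Passage to the Limit}

\begin{lemma}\label{lem:limit}
Let $\|K_n-K\|_2\to0$, and let $Z_n$ be as above with a common $s$. Suppose that the family $(\ip h{Z_nf})_{h,f}$ converges in finite-dimensional distributions. Then $(\sd,\sa)(K_n,Z_n)$ converges in distribution, and the limit law depends only on $K$ and on the law of the limiting family. If each $\ip h{Z_nf}$ converges in probability, then so does $(\sd,\sa)(K_n,Z_n)$.
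\end{lemma}

\begin{proof}
If $K'=\sum_{i\le l}\phi_i\psi_i^*$ has finite rank, then $\sd(K',Z_n)$ and $\sa(K',Z_n)$ are fixed polynomials in the variables $\ip{\psi_i}{Z_n\phi_j}$. So they converge. By Lemma \ref{lem:det}-(2) and Fatou's lemma, their limits are Cauchy in mean square as $K'\to K$. By the same lemma, replacing $K_n$ with such a $K'$ causes an error that is small uniformly in large $n$.
\end{proof}

\subsection{A Brief Comparison with Other Methods}

The variational method of \cite{RRV} requires the noise to be controlled by the quadratic form of the deterministic part. When $\theta=1$, the real part of that form contains no derivative, so this is impossible. The method of \cite{GL,GS} requires a semigroup, which need not exist.

Lemma \ref{lem:limit} only requires $K$ to be Hilbert--Schmidt. For $\theta=1$ this just fails: the interval $[p-1,p)$ contributes an amount of order $1/p$ to $\|K\|_2^2$. We therefore use Lemma \ref{lem:limit} on bounded intervals. In Section \ref{sec:cutoff} we show that the effect of the remaining noise on the resolvent is governed by the convergent series $\sum p^{-2}$.

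\section{Estimates for the Tridiagonal Part}\label{sec:tridiagonal}

\begin{notation}
For integers $p,T\ge1$, let $\one_p$ be multiplication by the indicator of the {\bf block} $[p-1,p)$. Let $\one_{\le T}:=\sum_{p\le T}\one_p$ and $\one_{>T}:=1-\one_{\le T}$. We write
\[
K_{pq}:=\one_pK\one_q,\qquad K^{[T]}:=K-\one_{>T}K\one_{>T}.
\]
The parameter $\zeta\ge1$ is real from now on, and $\eps_p:=1/(p+\zeta)$. Vectors in $\C^n$ are extended by zero. We put $(\nabla f)_k:=m(f_{k+1}-f_k)$ for $k\ge0$, and
\[
\|f\|_*^2:=a_n\,\frac1m\sum_{k\ge0}|(\nabla f)_k|^2+\frac1m\sum_k(x_k+\zeta)|f_k|^2=a_n\|\nabla f\|^2+\ip f{(x+\zeta)f}.
\]
We call a sequence $\Lambda_n\in[1,\infty]$ tight if $\lim_{L\to\infty}\limsup_n\P[\Lambda_n>L]=0$.
\end{notation}

This section proves two propositions.

\begin{proposition}\label{prop:blocks}
There are a deterministic constant $C_0$ and a tight sequence $\Lambda_n$, depending only on $J_n$, with the following property. For $\zeta\ge\Lambda_n$, the resolvent $K=(A_n+\zeta)^{-1}$ exists and satisfies
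\begin{equation}\label{eq:blocks}
\|K_{pp}\|_2^2\le C_0\eps_p,\qquad\|K_{pq}\|\le C_0\sqrt{\eps_p\eps_q}\,e^{-|p-q|},\qquad\operatorname{rank}K_{pq}\le1\ \text{ if }p\ne q .
\end{equation}
\end{proposition}

Note that \eqref{eq:blocks} implies
\begin{equation}\label{eq:Kbounds}
\|K\|\le C/\zeta,\qquad\|K^{[T]}\|_2^2\le CT/\zeta .
\end{equation}

\begin{proposition}\label{prop:local}
Every subsequence has a further subsequence along which the $J_n$ and $W$ can be coupled so that, almost surely, $\limsup\Lambda_n<\infty$ and the following holds. For all large $\zeta$, the resolvents $K_n=(A_n+\zeta)^{-1}$ and $K=(\cA+\zeta)^{-1}$ satisfy
\[
\|K_n-K\|\to0,\qquad\|K_n^{[T]}-K^{[T]}\|_2\to0\quad\text{for every }T.
\]
In particular, $K$ is almost surely compact and satisfies \eqref{eq:blocks} for all large $\zeta$.
\end{proposition}

\subsection{Coercivity}

The following lemma adapts an estimate of \cite[Section 5]{RRV} to all values of $\tau$. By the fourth moment bound, the event
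\begin{equation}\label{eq:chi}
\chi_k\le2\sqrt n\ \text{ for all }k,\qquad\chi_k\ge\sqrt n/2\ \text{ for }k\le n/2
\end{equation}
has probability $1-O(1/n)$. We set $\Lambda_n=\infty$ off this event.

\begin{lemma}\label{lem:coercive}
There are $c>0$ and a tight sequence $\Lambda_n$ such that
\[
\re\ip f{(A_n^s+\zeta)f}\ge c\|f\|_*^2\qquad\text{for all }f\in\C^n,\ \zeta\ge\Lambda_n,\ s\in[0,2].
\]
\end{lemma}

\begin{proof}
Suppose first that $s=0$ and that all $\eta_k,d_k$ vanish. Then $\re\ip f{A_n^0f}$ equals
\[
\frac1m\sum_{k=0}^na_n\sqrt{1-k/n}\,|(\nabla f)_k|^2+\frac1m\sum_{k=1}^n\frac{\sqrt n}m\big(2\sqrt n-\sqrt{n-k}-\sqrt{n-k+1}\big)|f_k|^2 .
\]
The coefficient of $|f_k|^2$ in the second sum is at least $x_k/2$. For $k>n/2$, we have $a_n|(\nabla f)_k|^2\le4x_k|f_k|^2+4x_{k+1}|f_{k+1}|^2$. Hence the expression is at least $c_0(a_n\|\nabla f\|^2+\ip f{xf})$ for an absolute constant $c_0$.

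We now add the noise. Let $\omega_p$ be $m^{-1/2}$ times the largest absolute partial sum of the $\eta_k$ or of the $d_k$ within block $p$. Assumption \ref{as:moments} and Doob's inequality give $\E\omega_p^4\le C$. Summation by parts gives, for sums over block $p$ and any sequence $u$,
\[
\Big|m^{-1/2}\sum\eta_ku_k\Big|\le C\omega_p\Big(\frac1m\sum|u_k|+\sum|u_{k+1}-u_k|\Big),
\]
and likewise for $d_k$. We apply this to $u_k=\bar f_kf_{k+1}$ and $u_k=|f_k|^2$. Since $\gamma_n/m\le2\sqrt{a_n/m}$, the noise changes the form by at most
\[
C\sqrt{a_n}\sum_p\omega_p\big(\|f\|_{(p)}^2+\|f\|_{(p)}\|\nabla f\|_{(p)}\big)\le\frac{c_0}2a_n\|\nabla f\|^2+C\sum_p(1+\omega_p^2)\|f\|_{(p)}^2 .
\]
Here $\|\cdot\|_{(p)}$ is the $L^2$ norm over block $p$ and its neighbors. For every $\delta>0$,
\[
\P\big[\sup_p(\omega_p^2-\delta p)>L\big]\le C\sum_p(\delta p+L)^{-2}\xrightarrow[L\to\infty]{}0 .
\]
So the last sum is at most $\frac{c_0}2\ip f{xf}+L_n\|f\|^2$ for a tight sequence $L_n$.

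Finally, passing from $A_n^0$ to $A_n^s$ changes the off-diagonal entries of the real part by at most
\[
\gamma_n\chi_k\,\big|e^{s/m}+\tau e^{-s/m}-1-\tau\big|\le C\,\frac nm\Big(\frac{1-\tau}m+\frac1{m^2}\Big)\le C .
\]
We may therefore take $\Lambda_n=2L_n+C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:blocks}}

Let $\zeta\ge\Lambda_n$ and $K^s:=(A_n^s+\zeta)^{-1}$. Lemma \ref{lem:coercive} gives
\[
\|(x+\zeta)^{1/2}K^s(x+\zeta)^{1/2}\|\le1/c .
\]
Since $K=E_n^{1-s}K^sE_n^{s-1}$, the choices $s=0$ and $s=2$ give the second bound in \eqref{eq:blocks}. This is the argument of Combes and Thomas \cite{CT}.

Next, cut the index set into a lower part and an upper part. The off-diagonal blocks of $A_n+\zeta$ have rank at most one, and its diagonal blocks are invertible by coercivity. By the block inversion formula, the off-diagonal blocks of $K$ have rank at most one. This proves the third claim.

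For the first claim we show that the diagonal entries satisfy
\begin{equation}\label{eq:diag}
K(k,k)\le C/m .
\end{equation}
Principal minors of a tridiagonal matrix depend on opposite off-diagonal entries only through their product. Hence $K(k,k)$ is unchanged if we replace $A_n$ by the symmetric matrix $B$ with the same diagonal and with off-diagonal entries $-\sqrt\tau\,\gamma_n\chi_j$. These entries are nonpositive, so $\ip f{Bf}\ge\ip{|f|}{B|f|}$. For $f\ge0$,
\[
\ip f{Bf}=\re\ip f{A_n^0f}+(1-\sqrt\tau)^2\,\frac{\gamma_n}m\sum_j\chi_jf_jf_{j+1}.
\]
For $j\le n/2$, we use $\gamma_n\chi_j\ge n/(2m)$ and $f_j^2\le2f_jf_{j+1}+(f_{j+1}-f_j)^2$. For $j>n/2$, we use $x_j\ge n/(2m)$. Together with Lemma \ref{lem:coercive}, these give
\[
\ip f{(B+\zeta)f}\ge c\Big(a_n\|\nabla f\|^2+\big(1+(1-\tau)^2\tfrac nm\big)\|f\|^2\Big)\qquad(f\ge0).
\]
Now $f_k^2\le2\|f\|\,\|\nabla f\|$ and $a_n(1-\tau)^2n/m\ge b_n^2/4$. So the right side is at least $c\sqrt{a_n+b_n^2/4}\,f_k^2\ge c'f_k^2$. It follows that $B+\zeta$ is positive definite and that
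\[
mK(k,k)=\sup_f\frac{|f_k|^2}{\ip f{(B+\zeta)f}}\le C,
\]
which is \eqref{eq:diag}.

Let $e_k$ be the $k$-th coordinate vector, normalized in $L^2$, and put $f=Ke_k$. Lemma \ref{lem:coercive} and \eqref{eq:diag} give
\[
c\,\ip f{(x+\zeta)f}\le\re\ip f{e_k}=K(k,k)\le C/m .
\]
Summing over the at most $m$ indices $k$ in block $p$ yields $\|K_{pp}\|_2^2\le C\eps_p$. \qed

\subsection{Proof of Proposition \ref{prop:local}}

By the invariance principle, the walks $m^{-1/2}\sum_{k\le mx}\eta_k$ and $m^{-1/2}\sum_{k\le mx}d_k$ converge to independent Brownian motions $W^\eta$ and $W^d$, with variances $1/(2\beta)$ and $2/\beta$. By Skorokhod's theorem we may assume, along a subsequence, that they converge locally uniformly and that $\Lambda_n$ converges to a finite limit, almost surely. We choose $W$ so that $\frac2{\sqrt\beta}W=-(2W^\eta+W^d)$. Fix a large $\zeta$.

We claim that
\begin{equation}\label{eq:weakstrong}
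g_n\rightharpoonup g\text{ weakly in }L^2\quad\Longrightarrow\quad K_ng_n\to Kg\text{ in }L^2 .
\end{equation}
Put $f_n=K_ng_n$. By Lemma \ref{lem:coercive}, $\|f_n\|_*\le C$, so $\int_L^\infty|f_n|^2\le C/L$. It therefore suffices to show that every subsequence has a further subsequence along which $u_n:=E_n^{-1}f_n$ converges locally uniformly to $e^{-x}Kg$. We have
\begin{equation}\label{eq:un}
(D+V+N+\zeta)u_n=E_n^{-1}g_n,
\end{equation}
where $g_n$ is replaced by its projection on $\C^n$, and
\begin{align*}
(Du)_k&=\gamma_n\sqrt n\,\big((1+\tau)u_k-u_{k-1}-\tau u_{k+1}\big),\\
(Vu)_k&=\gamma_n(\sqrt n-\sqrt{n-k+1})\,u_{k-1}+\tau\gamma_n(\sqrt n-\sqrt{n-k})\,u_{k+1},\\
(Nu)_k&=-\gamma_n\big(\eta_{k-1}u_{k-1}+\sqrt\tau\,d_ku_k+\tau\eta_ku_{k+1}\big).
\end{align*}
On smooth compactly supported functions, $D=-a_n\partial_x^2+b_n\partial_x+o(1)$. Also, $\gamma_n(\sqrt n-\sqrt{n-k})=x_k/(1+\tau)+o(1)$ locally uniformly, and $\gamma_n/m=\frac2{1+\tau}\sqrt{a_n/m}$.

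\subsubsection{The Case $\theta<1$}
Here $\tau\to1$ and $a_n$ is bounded below, so $\|\nabla u_n\|$ is bounded. Along a subsequence, $u_n\to u$ locally uniformly and $\nabla u_n\rightharpoonup u'$, with $e^xu\in L^*$. Test \eqref{eq:un} against $h\in C_c^\infty(0,\infty)$. Summation by parts gives
\[
\ip h{Nu_n}\to-2\sqrt{(1-\theta)/\beta}\int W\,(\bar hu)'\,dx .
\]
The other terms converge to $\ip h{(-(1-\theta)\partial_x^2+\theta\partial_x+x+\zeta)u}$ and $\ip h{e^{-x}g}$. Since $C_c^\infty(0,\infty)$ is a form core for $\cA$, we conclude that $e^xu=Kg$.

\subsubsection{The Case $\theta=1$}
Here $a_n\to0$, $b_n\to1$ and $m(1-\tau)\to\infty$. Fix an integer $L$. For $1\le l\le Lm$, define
\[
h_k=1-\tau^k\quad(0\le k\le l),\qquad h_k=(1-\tau^l)\tau^{k-l}\quad(k\ge l),
\]
with $0^0=1$. A direct computation shows that $(D^\top h)_k=mb_n\one_{\{k=l\}}$. Moreover,
\[
\|h-\one_{[0,x_l]}\|^2\le\frac2{m(1-\tau)}\to0,\qquad a_n\|\nabla h\|^2\le2a_nm(1-\tau)\le C .
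\]
Let $\varphi$ be smooth, equal to $1$ on $[0,L+1]$ and to $0$ beyond $L+2$. Then
\[
(D^\top(\varphi h))_k=mb_n\one_{\{k=l\}}+O(\tau^m),
\]
where the error term is supported in $[0,L+3]$. Hence $\ip{\varphi h}{Du_n}=b_n(u_n)_l+o(1)$. This and the following estimates are uniform in $l$.

To bound $\ip{\varphi h}{Nu_n}$, fix $\delta>0$. On $[0,L+3]$, write each of the two random walks as a fixed smooth function plus a remainder, which is at most $\delta$ for large $n$. The smooth functions contribute $O(\sqrt{a_n})$. After summation by parts, the remainders contribute at most
\[
C\delta\sqrt{a_n}\,\big(\|\nabla(\varphi h)\|\,\|u_n\|+\|\varphi h\|\,\|\nabla u_n\|\big)\le C\delta .
\]
Thus $\ip{\varphi h}{Nu_n}\to0$. Testing \eqref{eq:un} against $\varphi h$ now gives
\[
b_n(u_n)_l=\int_0^{x_l}\big(e^{-y}g_n(y)-(y+\zeta)u_n(y)\big)\,dy+o(1).
\]
Along a subsequence $u_n\rightharpoonup u$, and then the right side converges uniformly in $x_l\le L$. So $u_n\to u$ locally uniformly, where $u'+(x+\zeta)u=e^{-x}g$ and $u(0)=0$. This means that $e^xu=Kg$.

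\subsubsection{Conclusion}
This proves \eqref{eq:weakstrong}, which also holds along any further subsequence. If $g_j\rightharpoonup g$, choose $n_j\uparrow\infty$ with $\|(K_{n_j}-K)g_j\|\to0$. Then \eqref{eq:weakstrong} gives $Kg_j\to Kg$, so $K$ is compact. Applying \eqref{eq:weakstrong} to unit vectors that nearly attain $\|K_n-K\|$ then shows that $\|K_n-K\|\to0$. The bounds \eqref{eq:blocks} pass to the limit.

For the Hilbert--Schmidt convergence, take $\zeta'>\zeta$ and write
\[
K_n(\zeta)\one_{\le T}=K_n(\zeta')\one_{\le T}+(\zeta'-\zeta)\,K_n(\zeta)\cdot K_n(\zeta')\one_{\le T}.
\]
By \eqref{eq:Kbounds}, the first term has Hilbert--Schmidt norm at most $C\sqrt{T/\zeta'}$, and the same is true for $K$. In the second term, $K_n(\zeta)$ converges in norm to a compact operator. The other factor converges in norm and is bounded in $\|\cdot\|_2$. Approximating $K(\zeta)$ by finite-rank operators, we see that the product converges in $\|\cdot\|_2$. Now let $\zeta'\to\infty$. The same argument applies to $\one_{\le T}K_n$. \qed

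\section{Removal of the Spatial Cutoff}\label{sec:cutoff}

\begin{definition}
A random operator $Z$ on $L^2$ is {\bf admissible} if the following hold in some orthonormal basis whose elements are each supported in one block.
\begin{enumerate}
\item $Z$ has finitely many nonzero entries, which are independent and centered.
\item $Z_{pq}=0$ for $p>q$.
\item For $p\le q$, the entries of $Z_{pq}$ have $L^4$ norm at most $C_0e^{-(q-p)}$.
\end{enumerate}
We write $Z^T:=\one_{\le T}Z\one_{\le T}$.
\end{definition}

After enlarging $C_0$, all the operators $Z_n$ and $Z^{(N)}$ are admissible. For $Z_n$ this follows from \eqref{eq:Zn}.

\begin{proposition}\label{prop:cutoff}
Let $K$ be a deterministic operator satisfying \eqref{eq:blocks}, and let $Z$ be admissible. There is a constant $C$, depending only on $C_0$, such that for $\zeta\ge C$ there is an event $\Omega$ with $\P[\Omega^c]\le C/\zeta$ and the following properties. On $\Omega$, the operators
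\[
R:=(1-KZ)^{-1}K,\qquad R^T:=(1-KZ^T)^{-1}K\quad(T\ge1)
\]
exist, and $\|R\|\le C$. Moreover,
\begin{equation}\label{eq:cutoff}
\E\big[\|R-R^T\|^2;\Omega\big]\le C/T,
\end{equation}
and for every deterministic $g\in L^2$,
\begin{equation}\label{eq:vector}
\E\big[\|(R-K)g\|^2+\|(R-K)^*g\|^2;\Omega\big]\le C\|g\|^2/\zeta^3 .
\end{equation}
\end{proposition}

The proof first treats one block, then the block diagonal part of $K$, and then all of $K$. The algebra in the last two steps is the two-potential formula of scattering theory.

\subsection{Step 1: One Block}

Put $\sd_p:=\sd(K_{pp},Z_{pp})$ and $\Omega_p:=\{|\sd_p|\ge1/2\}$. The variable $\tr K_{pp}Z_{pp}$ is a sum of independent centered terms, so its fourth moment is at most $C\|K_{pp}\|_2^4\le C\eps_p^2$. By Lemma \ref{lem:det}-(1), the second moment of $\sd_p-1+\tr K_{pp}Z_{pp}$ is also at most $C\eps_p^2$. Hence $\P[\Omega_p^c]\le C\eps_p^2$, and the event $\Omega_0:=\bigcap_{p\ge1}\Omega_p$ satisfies $\P[\Omega_0^c]\le C/\zeta$.

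Let $P$ and $Q$ be deterministic Hilbert--Schmidt operators, with $P$ defined on $L^2[p-1,p)$ and $Q$ taking values there. We claim that
\begin{equation}\label{eq:oneblock}
\begin{aligned}
\E\big[\|P(1-Z_{pp}K_{pp})^{-1}\|_2^2;\Omega_p\big]&\le C\|P\|_2^2,\\
\E\big[\|(1-K_{pp}Z_{pp})^{-1}Q\|_2^2;\Omega_p\big]&\le C\|Q\|_2^2,\\
\E\big[\|PZ_{pp}(1-K_{pp}Z_{pp})^{-1}Q\|_2^2;\Omega_p\big]&\le C\|P\|_2^2\|Q\|_2^2 .
\end{aligned}
\end{equation}
By homogeneity, we may assume that $\|P\|_2=\|Q\|_2$ is a small constant depending on $C_0$. Enlarge $L^2[p-1,p)$ by the domain of $Q$ and the target space of $P$, and put
\[
\hat K=\begin{pmatrix}K_{pp}&Q\\P&0\end{pmatrix},\qquad\hat Z=\begin{pmatrix}Z_{pp}&0\\0&0\end{pmatrix}.
\]
Then $\sd(\hat K,\hat Z)=\sd_p$, and the three operators in \eqref{eq:oneblock} are blocks of $\sa(\hat K,\hat Z)/\sd_p$. The claim follows from Lemma \ref{lem:det}-(1).

\subsection{Step 2: The Block Diagonal Part}

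Let $K_D$ and $Z_D$ be the block diagonal parts of $K$ and $Z$, and let $Z_O:=Z-Z_D$. On $\Omega_0$, put $r:=(1-K_DZ_D)^{-1}K_D$. Then
\[
1-K_DZ=(1-K_DZ_D)(1-rZ_O),
\]
and $rZ_O$ is nilpotent. Hence $\Theta:=Z(1-K_DZ)^{-1}$ exists on $\Omega_0$ and equals
\begin{equation}\label{eq:chains}
\Theta=Z_D(1-K_DZ_D)^{-1}+(1-Z_DK_D)^{-1}\sum_{l\ge0}Z_O(rZ_O)^l\,(1-K_DZ_D)^{-1}.
\end{equation}

\begin{lemma}\label{lem:chains}
Let $P$ and $Q$ be deterministic bounded operators, with $P$ defined on $L^2$ and $Q$ taking values in $L^2$. Suppose that the operators $P\one_p$ have mutually orthogonal ranges, or that the operators $(\one_qQ)^*$ do. Then
\[
\E\big[\|P\Theta Q\|_2^2;\Omega_0\big]\le C\sum_{p\le q}e^{-(q-p)}\,\|P\one_p\|_2^2\,\|\one_qQ\|_2^2 .
\]
\end{lemma}

\begin{proof}
Insert \eqref{eq:chains} and expand in blocks. The first term gives a sum over $p$. Its summands are orthogonal in the Hilbert--Schmidt inner product, by hypothesis. The last line of \eqref{eq:oneblock} bounds them by the terms with $p=q$.

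The second term gives a sum, over chains $p=p_0<p_1<\dots<p_l=q$ with $l\ge1$, of the operators
\[
P\one_p(1-Z_{pp}K_{pp})^{-1}\;Z_{p_0p_1}\,r_{p_1p_1}\,Z_{p_1p_2}\cdots Z_{p_{l-1}p_l}\;(1-K_{qq}Z_{qq})^{-1}\one_qQ .
\]
Condition on $Z_D$, which determines $\Omega_0$. Each of these operators is linear in each of the independent centered blocks $Z_{p_{i-1}p_i}$. Different chains use different sets of blocks. Hence the chain terms are centered and mutually orthogonal.

If $B$ and $B'$ are independent of $Z_{p'q'}$, then averaging over that block gives
\[
\E\big[\|BZ_{p'q'}B'\|_2^2\,\big|\,B,B'\big]\le C_0^2e^{-2(q'-p')}\|B\|_2^2\|B'\|_2^2 .
\]
We apply this along the chain. We then average over the independent diagonal blocks using \eqref{eq:oneblock}. In particular, its second line with $Q=K_{p_ip_i}$ gives $\E[\|r_{p_ip_i}\|_2^2;\Omega_{p_i}]\le C/\zeta$. Summing over the possible sets of intermediate points, the chains from $p$ to $q$ contribute at most
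\[
Ce^{-2(q-p)}(1+C/\zeta)^{q-p-1}\,\|P\one_p\|_2^2\,\|\one_qQ\|_2^2 .
\]
For large $\zeta$ this gives the result.
\end{proof}

\subsection{Step 3: The Off-Diagonal Blocks}

By \eqref{eq:blocks}, for $p\ne q$ we can write $K_{pq}=u_{pq}v_{pq}^*$, where $u_{pq}$ is supported in block $p$, $v_{pq}$ is supported in block $q$, and
\[
\|u_{pq}\|^2\le C_0\eps_pe^{-|p-q|},\qquad\|v_{pq}\|^2\le C_0\eps_qe^{-|p-q|}.
\]
Let $\mathcal F$ be a Hilbert space with an orthonormal basis $(\delta_{pq})_{p\ne q}$. Define bounded operators $U,V:\mathcal F\to L^2$ by $U\delta_{pq}=u_{pq}$ and $V\delta_{pq}=v_{pq}$. Then $K=K_D+UV^*$. Let $\Pi$ be the projection of $L^2\oplus\mathcal F$ onto $\mathcal F$, and put
\[
P:=\begin{pmatrix}K_D\\V^*\end{pmatrix},\qquad Q:=\begin{pmatrix}K_D&U\end{pmatrix},\qquad U':=\begin{pmatrix}1&U\end{pmatrix},\qquad V':=\begin{pmatrix}1\\V^*\end{pmatrix}.
\]
Thus $K=U'P=QV'$ and $UV^*=Q\Pi P$. Both orthogonality hypotheses of Lemma \ref{lem:chains} hold for $P$ and $Q$, and $\|P\one_p\|_2^2+\|\one_pQ\|_2^2\le C\eps_p$.

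Put $Y:=P\Theta Q$. By \eqref{eq:chains}, replacing $Z$ with $Z^T$ replaces $\Theta$ with $\Theta\one_{\le T}$. It therefore replaces $Y$ with $Y^T:=P\Theta\one_{\le T}Q$, and $\|Y^T\|_2\le\|Y\|_2$ by orthogonality. Since $\sum_{p\le q}e^{-(q-p)}\eps_p\le C\eps_q$, Lemma \ref{lem:chains} gives
\begin{equation}\label{eq:Y}
\E\big[\|Y\|_2^2;\Omega_0\big]\le C\sum_q\eps_q^2\le\frac C\zeta,\qquad\E\big[\|Y-Y^T\|_2^2;\Omega_0\big]\le C\sum_{q>T}\eps_q^2\le\frac CT .
\end{equation}
Let $\Omega:=\Omega_0\cap\{\|Y\|_2\le1/2\}$. Then $\P[\Omega^c]\le C/\zeta$.

On $\Omega$ we have the factorization
\[
1-KZ=(1-Q\Pi P\Theta)(1-K_DZ).
\]
The first factor is invertible because $1-Y\Pi$ is. Using $R-K=KZ(1-KZ)^{-1}K$, we obtain
\begin{equation}\label{eq:R}
R-K=U'(1-Y\Pi)^{-1}YV'=U'(1-Y\Pi)^{-1}P\Theta K=K\Theta Q(1-\Pi Y)^{-1}V' .
\end{equation}
The first identity also holds for $R^T$ and $Y^T$. The map $Y\mapsto(1-Y\Pi)^{-1}Y$ is bounded and Lipschitz on $\{\|Y\|\le1/2\}$. So $\|R\|\le C$, and \eqref{eq:cutoff} follows from \eqref{eq:Y}.

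Finally, apply Lemma \ref{lem:chains} to the pairs $(P,Kg)$ and $(g^*K,Q)$, where the vector $Kg$ is viewed as a map from $\C$. This gives
\[
\E\big[\|P\Theta Kg\|^2+\|g^*K\Theta Q\|^2;\Omega_0\big]\le\frac C\zeta\big(\|Kg\|^2+\|K^*g\|^2\big).
\]
Together with \eqref{eq:Kbounds} and the last two expressions in \eqref{eq:R}, this proves \eqref{eq:vector}. \qed

\section{Proof of Theorems \ref{thm:construction} and \ref{thm:main}}\label{sec:proofmain}

Every choice of $\theta$, $\beta$ and type of noise arises from some sequence of models satisfying our assumptions. So Proposition \ref{prop:local} is available for Theorem \ref{thm:construction} as well. Write
\[
H_n^T:=A_n-Z_n^T,\qquad\cH_N:=\cA-Z^{(N)},\qquad\cH_N^T:=\cA-(Z^{(N)})^T .
\]

\subsection{Step 1: Reduction to a Bounded Interval}

Condition on $J_n$, and apply Propositions \ref{prop:blocks} and \ref{prop:cutoff} together with (G1). For $\delta>0$ and large $\zeta$, we get
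\[
\P\big[\gap(H_n,H_n^T)>\delta\big]\le\P[\Lambda_n>\zeta]+\frac C\zeta+\frac{C_\zeta}{\delta^2T}.
\]
The same argument applies to $\cH_N$, by the last statement of Proposition \ref{prop:local}. Letting $T\to\infty$ and then $\zeta\to\infty$ yields
\begin{equation}\label{eq:step1}
\lim_{T\to\infty}\limsup_{n\to\infty}\P\big[\gap(H_n,H_n^T)>\delta\big]=0,\qquad\lim_{T\to\infty}\sup_N\P\big[\gap(\cH_N,\cH_N^T)>\delta\big]=0 .
\end{equation}

\subsection{Step 2: Convergence on a Bounded Interval}

For all $h,f\in L^2$, we have $\ip h{Z^{(N)}f}\to\ip h{Zf}$ in mean square. Also, the family $\ip h{Z_nf}$ converges to $\ip h{Zf}$ in finite-dimensional distributions. Indeed, by \eqref{eq:Zn} these variables are linear combinations of the $g_{kj}$ whose largest coefficient tends to zero. Their covariances, with and without complex conjugation, converge by Assumption \ref{as:variances}. So Lyapunov's central limit theorem applies.

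Fix $T$. It is enough to argue along subsequences, so we use the coupling of Proposition \ref{prop:local} and condition on $W$ and the $J_n$. Let $\zeta$ be large. We have $K_nZ_n^T=K_n^{[T]}Z_n^T$ and $Z_n^T(K_n-K_n^{[T]})=0$. Hence the resolvent of $H_n^T$ at $\zeta$ equals
\begin{equation}\label{eq:cramer}
K_n-K_n^{[T]}+\frac{\sa(K_n^{[T]},Z_n^T)}{\sd(K_n^{[T]},Z_n^T)}
\end{equation}
whenever the denominator is nonzero. The same formula holds for $\cH_N^T$, with $K$ and $(Z^{(N)})^T$.

By Lemma \ref{lem:limit}, the pair $(\sd,\sa)$ for $\cH_N^T$ converges in probability to some $(\sd_\infty,\sa_\infty)$. The pair for $H_n^T$ converges in distribution to the same limit. By Lemma \ref{lem:det}-(1) and \eqref{eq:Kbounds},
\[
\P[|\sd_\infty|<1/2]\le CT/\zeta .
\]
In this step $\zeta$ can be taken arbitrarily large, and the gap does not depend on it. By (G1) and \eqref{eq:cramer}, we conclude that $\cH_N^T$ is Cauchy in probability as $N\to\infty$. Its limit $\cH^T\in\mathfrak G$ has resolvent $K-K^{[T]}+\sa_\infty/\sd_\infty$ on the event $\{\sd_\infty\ne0\}$. For the same reasons, $H_n^T\to\cH^T$ in distribution.

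Combining this with \eqref{eq:step1}, we find that $\cH_N$ is Cauchy in probability. Call its limit $\cH\in\mathfrak G$. Then $\cH^T\to\cH$ in probability, and $H_n\to\cH$ in distribution by \cite[Theorem 3.2]{Billingsley}.

\subsection{Step 3: The Limit Is an Operator}

Pass to a subsequence along which $\cH_N\to\cH$ almost surely. Fix $g\in L^2$ and $\delta>0$. By Propositions \ref{prop:local} and \ref{prop:cutoff}, the resolvent $R_N$ of $\cH_N$ at $\zeta$ exists and satisfies
\[
\|R_N\|\le C,\qquad\|\zeta(R_N-K)g\|+\|\zeta(R_N-K)^*g\|\le\delta
\]
with probability $1-o(1)$ as $\zeta\to\infty$, uniformly in $N$. With at least the same probability, this happens for infinitely many $N$. By (G2), $\cH$ then has a resolvent $R$ at $\zeta$. It is compact, being a norm limit of compact operators, and it satisfies the same bounds. In particular, $\cH$ almost surely has a compact resolvent at some point.

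The operators $\cA$ and $\cA^*$ are densely defined, and $\|\zeta K\|\le C$. Therefore $\zeta Kg\to g$ and $\zeta K^*g\to g$ as $\zeta\to\infty$. The ranges of $R$ and of $R^*$ do not depend on $\zeta$. It follows that $g$ almost surely lies in the closure of both ranges. Letting $g$ run through a countable dense set, we see that $R$ has dense range and is injective. So $\cH$ is the graph of the closed, densely defined operator $R^{-1}-\zeta$. This proves Theorem \ref{thm:construction}.

Since $\mathfrak G$ is Polish, Skorokhod's theorem provides a coupling with $H_n\to\cH$ almost surely. Statement (1) of Theorem \ref{thm:main} is then (G2). By the resolvent identity, the convergence is locally uniform on the resolvent set. Integrating over circles gives statement (2). For statement (3), apply the Riesz projection of $H_n$ to $f$ and multiply by $E_n^{-1}$. \qed

\subsection{Proof of Corollary \ref{cor:arnoldi}}\label{sec:proofarnoldi}

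The form inequalities of Section \ref{sec:tridiagonal} remain valid for vectors supported on the first $k_n$ coordinates. The proof of Proposition \ref{prop:local} uses the equation only on bounded intervals. Hence Propositions \ref{prop:blocks} and \ref{prop:local} hold for the corner of $A_n$, with the same $\Lambda_n$ and the same limit $K$. The corner of $Z_n$ is admissible, so \eqref{eq:step1} holds for $\hat H_n$.

For fixed $T$ and large $n$, the two models have the same noise $Z_n^T$. Lemma \ref{lem:det} and \eqref{eq:cramer} then show, as in Step 2, that $\gap(H_n^T,\hat H_n^T)\to0$ in probability. The result follows from \eqref{eq:step1}. \qed

\section{Proof of Theorem \ref{thm:semigroup}}\label{sec:proofsemigroup}

\subsection{Step 1: A Common Sector}

Since $\theta<1$, we have $a_n\ge c$ and $1-\tau\le C/m$ for large $n$. On the $m$ sites of block $p$, let
\[
\mathsf N_p:=-a_n\Delta_p+p+\zeta,
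\]
where $\Delta_p$ is the discrete Neumann Laplacian with mesh $1/m$. The eigenvalues of $-\Delta_p$ are $4m^2\sin^2(\pi j/2m)\ge4j^2$ for $0\le j<m$. Hence
\[
\tr\mathsf N_p^{-1}\le C\sqrt{\eps_p},\qquad\sum_p\ip{\one_pf}{\mathsf N_p\one_pf}\le2\|f\|_*^2 .
\]
Put $\nu_{pq}:=\|\mathsf N_p^{-1/2}(Z_n)_{pq}\mathsf N_q^{-1/2}\|_2$. This is the norm of a sum of independent centered vectors in a Hilbert space, so $\E\nu_{pq}^4\le Ce^{-4(q-p)}\eps_p\eps_q$. Summing over $p$, we see that
\[
\nu:=\sum_{l\ge0}\sup_p\nu_{p,p+l}
\]
has $L^4$ norm at most $C\zeta^{-1/4}$. By the Cauchy--Schwarz inequality, $|\ip f{Z_nf}|\le2\nu\|f\|_*^2$.

On the event \eqref{eq:chi}, the entries of $A_n-A_n^*$ are $O(m)$. Since $|\im(\bar f_{k+1}f_k)|\le|f_k|\,|(\nabla f)_k|/m$, this gives
\[
|\im\ip f{A_nf}|\le C\|f\|\,\|\nabla f\|\le C\|f\|_*^2 .
\]
Together with Lemma \ref{lem:coercive}, these bounds show that the numerical range of $H_n+\zeta$ lies in a fixed sector $\Sigma=\{|\im z|\le C_1\re z\}$, with probability tending to one as $n\to\infty$ and then $\zeta\to\infty$. Thus the least integer $\zeta_n\ge1$ with this property is tight.

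\subsection{Step 2: Contour Integrals}

Along a subsequence, we may assume that $(H_n,\zeta_n)$ converges almost surely. Then $\zeta_n$ is eventually equal to some $\zeta_\infty$, and for large $n$,
\[
\|(H_n-z)^{-1}\|\le\frac1{\operatorname{dist}(z,\Sigma-\zeta_\infty)},\qquad z\notin\Sigma-\zeta_\infty .
\]
By (G2), the same bound holds for $\cH$. Since $\cH$ is densely defined, $-\cH$ generates a holomorphic semigroup \cite[Section IX.1.6]{Kato}.

Both semigroups are given by the integral of $e^{-tz}$ against the resolvent, over the boundary of the sector $\Sigma-\zeta_\infty-1$. Dominated convergence gives $\|e^{-tH_n}-e^{-t\cH}\|\to0$. Finally, for each $L$, all eigenvalues of $H_n$ and of $\cH$ with real part at most $L$ lie in a fixed compact set. The convergence of the least real part therefore follows from Theorem \ref{thm:main}-(2). \qed

\end{document}
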